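\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\lv}{\mathfrak l}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\hf}{\frac12}
\newcommand{\Ber}{\mathrm{Ber}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newenvironment{pf}{\noindent{\em Proof}: }{\hfill$\Box$\medskip}

\begin{document}
\title{\normalsize\bf BOTT - BOREL - WEIL THEOREM FOR\\
CLASSICAL AND QUANTUM $GL(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The composition factors of every cohomology group of every irreducible
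homogeneous bundle on every flag supervariety of $GL(m|n)$ are determined,
both classically and for $U_q(gl(m|n))$ with $q$ not a root of unity.
For line bundles the answer is a product over the arcs of a weight diagram.
\end{abstract}

\section{\normalsize INTRODUCTION}

The representation theory of a complex reductive group is closely tied to the
geometry of its flag varieties. For the general linear supergroup the
irreducible characters have been known since the work of Serganova \cite{Se}
and Brundan \cite{Br}, but the geometric side of the theory has remained
incomplete. Our aim is to supply the Bott - Borel - Weil theorem for this
supergroup and for its quantum deformation.

The classical theorem \cite{Bott} concerns the bundle on $G/P$ attached to an
irreducible representation of a parabolic subgroup $P$. A regularity condition
decides whether it has any cohomology. If it does, the cohomology is one
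irreducible $G$ module, placed in one explicitly known degree.

The super version was asked for by Manin in 1981; see \cite{Sam}. Penkov
\cite{Pe} treated typical weights, and Penkov and Serganova \cite{PS} generic
ones. For the distinguished Borel subgroup the answer is a dual Kac module;
see Coulembier \cite{Co} for this and further results. Serganova \cite{Se} and
Gruson and Serganova \cite{GS} handled dominant weights on certain generalized
Grassmannians. The cohomology of the structure sheaf was computed in
\cite{GGNW} for a special class of parabolics, and by Sam and Snowden
\cite{SS} for super Grassmannians. Sam \cite{Sam} added Schur functors of
tautological bundles in a stable range. The recent paper \cite{GN} reformulates
the problem as one on the Lie superalgebra cohomology of projective modules.
As far as we know, the general case has remained open, even for line bundles
on complete flag supervarieties.

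In the quantum setting, Zhang \cite{Z96} realized the finite dimensional
irreps of $U_q(gl(m|n))$ as spaces of vector coherent states. These are
sections of bundles on projective superspace, that is, for the Levi
subalgebra $gl(m|n-1)\oplus gl(1)$. Later he proved a Borel - Weil theorem for
tensor irreps \cite{Z98}. He also computed the higher cohomology for parabolics
containing the distinguished Borel subalgebra, when the fibre is an irrep of
an even Levi subalgebra or a dual Kac module \cite{Z04}.

In this paper we treat all parabolics, all irreducible fibres with integral
weights, and all degrees, with no assumption of typicality or dominance. For
line bundles, the generating function of the multiplicities of an irrep is a
product with one factor for each arc of its weight diagram (Theorem
\ref{words} and Corollary \ref{line}). For fibres of higher dimension it is an
explicit finite linear combination of such products (Theorem \ref{general}).
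Bott's regularity condition is replaced by a condition of alternation (Theorem
\ref{vanishing}). The answers do not depend on $q$, and they appear to be new
already for $q=1$.

Section 2 is preparatory. Subsection 2.1 is a review, and subsection 2.2 turns
parabolic induction into an associative product. Subsections 2.3 to 2.5 study
this product in small rank and under translation functors. The use of arcs and
translation functors is due to Brundan \cite{Br} and Brundan and Stroppel
\cite{BS}. Section 3 contains the main results. Subsection 3.1 sets up a
recursion which removes one arc at a time; it was suggested by Khovanov's
calculus of tangles \cite{Kh}, which is not needed in the proofs. Subsection
3.2 proves the splitting on which the recursion depends. The last two
subsections deal with line bundles and with general irreducible bundles.

\section{\normalsize CLASSICAL AND QUANTUM GL(m$\mid$n)}
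\subsection{$U_q(gl(m|n))$ and its irreps}

Let $q\in\C^\times$ be either $1$ or not a root of unity. A parity sequence
$s=(s_1,\dots,s_{m+n})$, with $m$ entries $+1$ and $n$ entries $-1$, selects
simple roots $\epsilon_j-\epsilon_{j+1}$ for $\g=gl(m|n)$. We write $U(\g)$
for the corresponding Hopf superalgebra $U_q(gl(m|n))$, and $e_j,f_j$ for its
raising and lowering generators. For $q=1$ it is the enveloping superalgebra.
Unless stated otherwise, modules are locally finite weight modules with
integral weights, in which the weight $\lambda=\sum\lambda_j\epsilon_j$ has
parity $\sum_{s_j=-1}\lambda_j$. We denote by $V$ the natural module, by
$\one$ the trivial module, and by $\Ber$ the one dimensional module of weight
$\sum s_j\epsilon_j$.

The {\em labels} of $\lambda$ are the $\rho$ shifted coordinates
\[
a_j=s_j\lambda_j+\tfrac12(1-s_j)-(s_1+\dots+s_{j-1}).
\]
Tensoring with $\Ber$ raises them all by one. The {\em core} of $\lambda$ is
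the function $\kappa(a)=\sum_{j:\,a_j=a}s_j$ on $\Z$.

For the standard sequence $s=(+^m,-^n)$, the irrep of highest weight $\lambda$
is finite dimensional exactly when $a_1>\dots>a_m$ and
$a_{m+1}<\dots<a_{m+n}$. Such a weight is recorded by its {\em diagram}.
The vertex $a\in\Z$ carries $>$, $<$, $\times$ or $\circ$, according as $a$
occurs only among the first $m$ labels, only among the last $n$, among both,
or not at all. The symbols $>$ and $<$ record the core, and the other vertices
are called {\em free}. We draw {\em arcs} by repeatedly joining a $\times$ to
a $\circ$ on its right, when all free vertices between them have already been
joined. Each $\times$ is then the left end of one arc.

We use three standard facts.

\begin{description}
\item[(A)] Let $L(\mu)$, $K(\mu)$, $P(\mu)$ be the irrep, the Kac module and the
projective cover attached to a diagram $\mu$. There is a duality $\vee$ fixing
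the irreps. The space $\Ext^j(K(\lambda),K(\mu)^\vee)$ is $\C$ if $j=0$ and
$\lambda=\mu$, and is zero otherwise. The module $P(\mu)$ is finite dimensional
and has a Kac filtration, in which $K(\lambda)$ occurs $[K(\lambda):L(\mu)]$
times. These statements are formal consequences of the
Poincar\'e - Birkhoff - Witt (PBW) theorem \cite{Z93} and of complete
reducibility for the even subalgebra; see \cite{Zou,Br}.

\item[(B)] The central character of a highest weight module determines its
core. For $q=1$ the power sums $\sum s_ja_j^k$ are eigenvalues of central
elements. For $q\ne1$, the $R$ matrix attaches to each finite dimensional
module a central element, whose eigenvalue is the supercharacter of that module
at $q^{2(\lambda+\rho)}$ \cite{ZG,LWY}. The tensor modules thus yield the power
sums $\sum s_jq^{2ka_j}$, $k\ge1$.

\item[(C)] If $s_j\ne s_{j+1}$, the algebras for $s$ and for the transposed
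sequence are related by an odd reflection isomorphism \cite{Ya}. Up to Cartan
factors it exchanges $e_j$ and $f_j$, takes $e_{j\pm1}$ and $f_{j\pm1}$ to
$q$ commutators with $e_j$ and $f_j$ respectively, and fixes the other $e$'s
and $f$'s. Distant odd reflections commute. We use these maps to identify the
module categories for all $s$ with the standard one. Cores are preserved.
\end{description}

By (B), every module is a direct sum of modules having a single core. If $\mu$
has no arcs, it is the only diagram with its core, and $L(\mu)=K(\mu)=P(\mu)$.
For a complex $M$ we put
\[
\cP(M;\mu)=\sum_j t^j\,[H^j(M):L(\mu)],
\]
so that $\cP(M[-1];\mu)=t\,\cP(M;\mu)$. Complexes are regarded as objects of the
bounded below derived category, and $\Hom^*$ denotes morphisms of all degrees.

\subsection{Parabolic induction}

Cut $s$ into $r$ consecutive blocks, of sizes $m_j|n_j$. This defines a Levi
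subalgebra $U(\lv)$, the tensor product of the algebras of the blocks. Together
with all the $f_j$ it generates a parabolic subalgebra $U(\p)$. Modules for
$\lv$ are inflated to $\p$ along the projection $U(\p)\to U(\lv)$. By (C), the
order of the signs within a block is immaterial.

Let $\Ind$ be the right adjoint of restriction from $\g$ to $\p$. For $q=1$,
$R^j\Ind M$ is the $j$th cohomology group of the bundle on $G/P$ with fibre
$M$, and all flag supervarieties of $GL(m|n)$ arise in this way. For $q\ne1$ it
is the quantum analogue of this group; compare \cite{APW,Z04}. Given complexes
$M_j$ for the blocks, define
\[
M_1M_2\cdots M_r=R\Ind\Big(\boxtimes_{j}\,
(M_j\otimes\Ber^{\,c_j})\Big),\qquad c_j=\sum_{i<j}(m_i-n_i).
\]
The twists make the labels concatenate. Thus the cohomology of an irreducible
bundle is a product $L(\lambda^1)\cdots L(\lambda^r)$. If each block is written
in standard order, $\lambda^j$ is the diagram formed by the labels of the
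highest weight of the fibre which lie in the $j$th block.

Give $\epsilon_i$ the degree $-j$ when $i$ lies in the $j$th block. Then $U(\p)$
lives in degrees $\le0$, and its part of degree zero is $U(\lv)$. If the
$\p$ module $N$ lives in degrees $\le c$, and $M$ is a complex of $\lv$ modules
whose weights have degree $c$, then
\begin{equation}\label{top}
\Hom^*_\p(N,M)=\Hom^*_\lv(N_c,M).
\end{equation}
Indeed, passing to the submodule of degrees $\le c$, and then to the quotient
of degree $c$, are exact functors adjoint to the evident inclusions.

Tensoring with $V$ on the right decomposes as $\bigoplus_{i\in\Z}F_i$, where
$F_i$ lowers the core by one at $i$ and raises it by one at $i+1$. Its
biadjoint $E_i$ is a summand of tensoring with $V^*$.

\begin{lemma}\label{product}
\begin{enumerate}
\item The product is associative.
\item Cores add in a product of bounded complexes of finite dimensional
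modules. In particular, the product vanishes if the sum of the cores takes a
value outside $\{0,\pm1\}$.
\item There is a natural exact triangle
$M_1(F_iM_2)\to F_i(M_1M_2)\to(F_iM_1)M_2$. The same holds for $E_i$, with the
outer terms exchanged.
\end{enumerate}
\end{lemma}
\begin{pf}
Let $\p'\subset\p$ come from a subdivision of the blocks. Derived induction is
transitive and commutes with outer tensor products. For part 1 it therefore
suffices to show that $R\Ind_{\p'}^{\p}$ and $R\Ind_{\p'\cap\lv}^{\lv}$ commute
with inflation. For a finite dimensional $\lv$ module $Q$ put
$Q_k=(U(\p)/U(\p)_{<-k})\otimes_{U(\lv)}Q$. By the PBW theorem, $Q_k$ is finite
dimensional and exact in $Q$. Its restriction to $\p'$ is the analogous module
for the pair $\p'\supset\p'\cap\lv$. Now
$\Hom_\lv(Q,N)=\varinjlim\Hom_\p(Q_k,N)$, and likewise for the second pair.
Hence restriction to the subalgebras of degree zero preserves injectives and
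intertwines the two induction functors. The natural comparison map is
therefore an isomorphism.

For part 2, let $M$ be an irrep of $\lv$ and let $Q=P(\mu)$. Then
\[
\Hom_\g(Q,R^j\Ind M)=\Ext^j_\p(M^*,Q^*)
=\Ext^j_\g(U(\g)\otimes_{U(\p)}M^*,Q^*).
\]
The last group is taken among weight modules which are locally finite over
$\lv$. We may enlarge the category of $\p$ modules in this way, because an
injective resolution of $Q^*$ has degrees bounded below and so is locally
finite. The induced module is a lowest weight module, and (B) gives the claim.

Finally, $R\Ind$ commutes with tensoring by $V$. For two blocks, the
$\p$ module $V$ is an extension of their natural modules. Projecting onto a
fixed core gives part 3 for $F_i$, and $V^*$ gives it for $E_i$.
\end{pf}

\subsection{Modules of small rank}

Let $v_a$ and $w_a$ be the one dimensional modules with label $a$ for $gl(1|0)$
and $gl(0|1)$ respectively. The functor $F_i$ sends $v_i$ to $v_{i+1}$ and
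$w_{i+1}$ to $w_i$, and kills the others. The functor $E_i$ reverses these
moves. Bott's theorem for $gl(2)$, classical or quantum \cite{APW}, gives
\begin{equation}\label{even}
v_av_a=w_aw_a=0,\qquad v_av_b\cong v_bv_a[-1],\qquad
w_bw_a\cong w_aw_b[-1]\qquad(a<b).
\end{equation}
If a diagram $\mu$ has labels $a_j$, the product
$v_{a_1}\cdots v_{a_m}w_{a_{m+1}}\cdots w_{a_{m+n}}$ is $K(\mu)^\vee$. This is
seen by inducing first within the even subalgebra; the second step is an
exact coinduction.

For $gl(1|1)$, induction from a Borel subalgebra is exact and gives a two
dimensional module. If $a\ne b$ this module is irreducible and projective, and
\begin{equation}\label{odd}
v_aw_b\cong w_bv_a .
\end{equation}
Put $X_{a+\hf}=\Ber^a$, so that $X_d$ is indexed by the midpoint of its arc.
For equal labels we have nonsplit exact sequences
\begin{equation}\label{kac}
0\to X_{a+\hf}\to v_aw_a\to X_{a-\hf}\to0,\qquad
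0\to X_{a-\hf}\to w_av_a\to X_{a+\hf}\to0.
\end{equation}
On modules with zero core, $e_1$ and $f_1$ generate an exterior algebra. Hence
$\Ext^*(X_d,X_d)=\C[x]$, where $x$ has degree two and is a Yoneda product of
the two extensions (\ref{kac}). Let $Y_d$ be the cone of $x:X_d[-2]\to X_d$.
Then $\Hom^*(X_d,Y_d)=\C$. Splicing the sequences (\ref{kac}) represents $Y_d$
by a complex with two terms, so there are exact triangles
\begin{equation}\label{Y}
w_av_a[-1]\to Y_{a+\hf}\to v_aw_a,\qquad
v_aw_a[-1]\to Y_{a-\hf}\to w_av_a .
\end{equation}
The functors $E_i$ and $F_i$ kill $X_d$ and $Y_d$ unless $d=i+\hf$, and
$F_iX_{i+\hf}=w_iv_{i+1}$.

We call $v_a,w_a,X_d,Y_d$ {\em letters}, and their products {\em words}. The
subscript is the {\em position} of the letter. The letters $X_d,Y_d$ are also
called {\em tokens}. We write $m(y)|n(y)$ for the size of a letter $y$, which
is $1|0$, $0|1$ or $1|1$.

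\subsection{Translation functors}

For $q=1$ the two lemmas of this subsection are known \cite{Br,BS}. We give
proofs valid for all our values of $q$.

\begin{lemma}\label{translate}
Let the diagrams $\mu,\mu'$ differ only at $i,i+1$, and let $\Phi$ be as in one
of the following cases, where $y$ is $\circ$ or $\times$:
\[
F_i:\ ({>},y)\mapsto(y,{>}),\qquad E_i:\ ({<},y)\mapsto(y,{<}),\qquad
F_i:\ (\times,\circ)\mapsto({<},{>}).
\]
Then $[\Phi L(\nu):L(\mu')]=\delta_{\mu\nu}$ for all $\nu$. Hence
$\cP(M;\mu)=\cP(\Phi M;\mu')$ for every complex $M$.
\end{lemma}
\begin{pf}
Let $\Psi$ be the adjoint of $\Phi$. We must show $\Psi P(\mu')=P(\mu)$. The
translate of a Kac module has a Kac filtration, obtained by changing one label
in all ways that give a diagram. Also, a projective module is determined by its
Kac multiplicities. In the first two cases $\Phi$ and $\Psi$ are mutually
inverse on Kac modules, and hence on isomorphism classes of projectives. So
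$\Psi P(\mu')$ is indecomposable, and it has the quotient $K(\mu)$.

In the third case let $\mu^+$ have $(\circ,\times)$ at $i,i+1$. There is an
exact sequence
\begin{equation}\label{ses}
0\to K(\mu^+)\to E_iK(\mu')\to K(\mu)\to0,
\end{equation}
and $F_i$ takes both outer terms to $K(\mu')$. Therefore
$E_iP(\mu')=P(\mu)\oplus Q$ for some $Q$, and
$F_iE_iP(\mu')=P(\mu')^{\oplus2}$.

By (\ref{even}), $K(\mu^+)^\vee$ and $K(\mu)^\vee$ are equal shifts of words
$W_1v_{i+1}w_{i+1}W_2$ and $W_1v_iw_iW_2$, where $F_i$ kills the letters of
$W_1$ and $W_2$. The map $v_{i+1}w_{i+1}\to X_{i+\hf}\to v_iw_i$ becomes
invertible under $F_i$. By Lemma \ref{product}, so does the induced map
$K(\mu^+)^\vee\to K(\mu)^\vee$. This map is thus nonzero, and its image contains
the socle $L(\mu)$. By (A), $P(\mu)$ contains $K(\mu^+)$ as well as $K(\mu)$.
It follows that $F_iP(\mu)=P(\mu')^{\oplus2}$ and $F_iQ=0$. Then
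$\Hom(E_iP(\mu'),Q)=0$, so $Q=0$.
\end{pf}

The lemma holds for every parity sequence, since the characters of the
translates of a module are determined by the character of its tensor product
with $V$ or $V^*$. So we may rearrange a word before we translate it.

For a fixed core, let $\pi(z)$ be $z$ minus the number of core vertices to the
left of $z$. Let $|\mu|$ be the sum of $\pi(a)$ over the crosses $a$ of $\mu$.

\begin{lemma}\label{parity}
Let $M$ be a bounded complex with finite dimensional cohomology and a single
core. Suppose that for some integer $c$ we have $[H^j(M):L(\mu)]=0$ unless
$j\equiv|\mu|+c \pmod 2$. Then $M$ is a direct sum of shifts of irreps.
\end{lemma}
\begin{pf}
We first show that $\Ext^j(K(\lambda),L(\mu))=0$ unless
$j\equiv|\lambda|-|\mu|$. We use induction on the number of crosses, and then
on $j$. The claim is clear if there are no crosses or if $j=0$. The first two
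moves of Lemma \ref{translate} preserve the $\Ext$ groups and $|\cdot|$. So we
may assume that $\lambda$ has an arc $(i,i+1)$. Then (\ref{ses}) gives an exact
sequence
\[
\Ext^{j-1}(K(\lambda^+),L(\mu))\to\Ext^j(K(\lambda),L(\mu))\to
\Ext^j(K(\lambda'),F_iL(\mu)).
\]
Here $|\lambda^+|=|\lambda|+1$, and $F_iL(\mu)$ is zero or $L(\mu')$. In the
latter case $|\lambda'|-|\mu'|\equiv|\lambda|-|\mu|$. The claim follows.

Next we argue as in \cite{CPS}. Kac filtrations ordered by weight are
functorial. Thus a projective resolution $P_\bullet$ of $L(\lambda)$ is filtered
by the complexes $K(\nu)\otimes\Hom(P_\bullet,K(\nu)^\vee)^*$, and
\[
\dim\Ext^j(L(\lambda),L(\mu))\le\sum_{\nu,\ a+b=j}
\dim\Ext^a(K(\nu),L(\lambda))\,\dim\Ext^b(K(\nu),L(\mu)).
\]
The left side therefore vanishes unless $j\equiv|\lambda|-|\mu|$. Hence each
$H^a(M)$ is semisimple, and $\Ext^{a-b+1}(H^a(M),H^b(M))=0$ for all $a,b$. The
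truncation triangles of $M$ now split one after another.
\end{pf}

\subsection{Exchange relations}

\begin{lemma}\label{exchange}
\begin{enumerate}
\item Let the letter $y$ have a smaller position than the letter $z$, and
suppose they are not both tokens. Then $yz[m(y)m(z)]\cong zy[n(y)n(z)]$.
\item For $Z=X$ or $Y$, we have $v_aZ_{a+\hf}\cong Z_{a-\hf}v_a$ and
$w_aZ_{a+\hf}\cong Z_{a-\hf}w_a$.
\item $v_aw_av_a\cong v_aY_{a-\hf}$ and $w_av_aw_a\cong w_aY_{a+\hf}$.
\end{enumerate}
\end{lemma}
\begin{pf}
We claim that
\begin{align*}
v_aZ_{a-\hf}&\cong v_aZ_{a+\hf}[1]\cong Z_{a+\hf}v_a\cong Z_{a-\hf}v_a[1],\\
w_aZ_{a+\hf}&\cong w_aZ_{a-\hf}[1]\cong Z_{a-\hf}w_a\cong Z_{a+\hf}w_a[1].
\end{align*}
Multiply (\ref{Y}) on either side by $v_a$ or $w_a$, and use
$v_av_a=w_aw_a=0$. For $Z=Y$ this identifies all terms of the first line with
$v_aw_av_a$, and all terms of the second with $w_av_aw_a$.

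For $Z=X$, the same operation on (\ref{kac}) gives the first and the last
isomorphism in each line. It remains to compare $v_aX_{a-\hf}$ with
$X_{a-\hf}v_a$. A diagram $\mu$ with their core has one arc. If this arc is
$(b,b+1)$, then $F_b$ kills both letters, and $L(\mu)$ does not occur. If it is
$(a-1,a+1)$, we apply $F_{a-1}F_a$ and obtain $v_{a+1}v_aw_{a-1}$ and
$v_aw_{a-1}v_{a+1}$. These are one irrep, in degrees $0$ and $1$ respectively.
By Lemma \ref{translate} the two words are $L(\mu)$ and $L(\mu)[-1]$. For
$w_aX_{a-\hf}$ and $X_{a-\hf}w_a$ use $F_{a-1}E_a$; the degrees are now $1$ and
$0$. This proves the claim, and with it parts 2 and 3.

Part 1 is (\ref{even}) and (\ref{odd}) if there is no token. For a token at
distance $\hf$ from the other letter it is contained in the claim. Both sides
can be realized on the sequence $(+,-,+)$, or both on $(-,+,-)$. The
translation functors which move the other letter further away kill the token,
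and so give the general case.
\end{pf}

\section{\normalsize BOTT - BOREL - WEIL THEOREM}
\subsection{Reduced words}

Call a word {\em reduced} if its positions increase weakly, and its letters at
each vertex $a$ form one of $\emptyset$, $v_a$, $w_a$, $v_aw_a$, $w_av_a$. In the
last two cases we say that the vertex is {\em marked} $+$ and $-$ respectively.
We write $0$ for an unmarked vertex. A reduced word is {\em pure} if it has no
marks and no $Y$.

Let $\mu$ be a diagram of the same size and core as the word. We run through
its arcs from the inside outwards. An arc $C$ {\em receives} the tokens which
lie under it and under no smaller arc, together with the tokens released by the
maximal arcs inside it. Let $k=k_C$ be the number received, and put
$[k]=(t^k-t^{-k})/(t-t^{-1})$. The factor $f_C$, and the tokens which $C$
{\em releases}, are given by the following table.
\[
\begin{array}{l|c|l}
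\mbox{marks at the (left, right) ends}& f_C&\mbox{tokens released}\\ \hline
(0,0),\ \mbox{no $Y$ received}&[k]&\mbox{all but one $X$}\\
(0,0),\ \mbox{some $Y$ received}&t^{1-k}+t^{k}&\mbox{all but one $Y$}\\
(+,0)\ \mbox{or}\ (0,-)&t^{-k}&\mbox{all}\\
(-,0)\ \mbox{or}\ (0,+)&t^{k}&\mbox{all}\\
(+,-)&t^{-k-1}&\mbox{all, and a new $Y$}\\
(-,+)&t^{k}&\mbox{all, and a new $Y$}\\
(+,+)\ \mbox{or}\ (-,-)&0&
\end{array}
\]
The process stops if a factor is zero. The number of tokens plus the number of
marks equals the number of arcs, and each arc with $f_C\ne0$ lowers this total
by one. So $\prod f_C\ne0$ forces every token to lie under an arc. It also
forces every arc to cover a token or a mark, or to end at a mark. For a given
word only finitely many $\mu$ have this property.

\begin{proposition}\label{reduced}
For a reduced word $W$ of size $m|n$, and $\mu$ with the same core,
\[
\cP(W;\mu)=t^{\binom m2}\prod_C f_C .
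\]
\end{proposition}
\noindent{\em Proof}: We use induction on the number of arcs. If there are none,
$W$ consists of the core letters in increasing order. It is then
$L(\mu)[-\binom m2]$ by (\ref{even}) and (\ref{odd}). Otherwise choose an
innermost arc $C$.

{\em Shrinking the arc.} Suppose that the right end of $C$ is $i+1$ and that $i$
is a core vertex. By part 2 of Lemma \ref{exchange}, we can move the tokens at
$i+\hf$ to $i-\hf$ with no shift. Next, by Lemma \ref{product}, (\ref{even})
and (\ref{odd}), we have
\[
\begin{array}{llll}
F_i:& v_i\mapsto v_{i+1},& v_iv_{i+1}w_{i+1}\mapsto v_iw_iv_{i+1},&
w_{i+1}v_iv_{i+1}\mapsto w_iv_iv_{i+1},\\
E_i:& w_i\mapsto w_{i+1},& v_{i+1}w_iw_{i+1}\mapsto v_iw_iw_{i+1},&
w_iw_{i+1}v_{i+1}\mapsto w_iv_iw_{i+1}.
\end{array}
\]
By (\ref{odd}), the words on the left cover all possibilities for the letters
of $W$ at $i$ and $i+1$. All other letters of $W$ are killed by these functors.
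So Lemma \ref{translate} lets us exchange the two vertices in $W$ and in $\mu$
simultaneously, and this changes neither side of the formula. Repeating this
step, we may assume that $C=(i,i+1)$.

We now apply $F_i$. It removes $C$ from $\mu$, and it kills the letters of $W$
outside $[i,i+1]$. Let $B$ be the word of $k$ tokens at $i+\hf$. Put
$T=w_iv_{i+1}$ and $\langle B\rangle=w_iBv_{i+1}$, which is reduced. By Lemma
\ref{exchange},
\begin{equation}\label{TB}
TB\cong\langle B\rangle[k],\qquad BT\cong\langle B\rangle[-k],
\end{equation}
and $B$ commutes with $v_aw_a$ and $w_av_a$. It suffices to show that $F_i$ turns
the part of $W$ in $[i,i+1]$ into $f_C$ copies of $\langle B'\rangle$. Here $B'$
consists of the tokens released by $C$, and $t$ is read as the shift $[-1]$.

{\em Marked ends.} We rearrange the word and then apply $F_i$, with
$Y=Y_{i+\hf}$:
\[
\begin{array}{lll}
(+,0):& v_iw_iB&\mapsto TB,\\
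(0,-):& w_{i+1}v_{i+1}B&\mapsto TB,\\
(-,0):& Bw_iv_i&\mapsto BT,\\
(0,+):& Bv_{i+1}w_{i+1}&\mapsto BT,\\
(+,-):& v_iw_iw_{i+1}v_{i+1}B&\mapsto w_iv_{i+1}w_{i+1}v_{i+1}B
        \cong TYB\cong\langle YB\rangle[k+1],\\
(-,+):& Bw_iv_iv_{i+1}w_{i+1}&\mapsto Bw_iv_iw_iv_{i+1}
        \cong Bw_iYv_{i+1}\cong\langle BY\rangle[-k],\\
(+,+):& v_iv_{i+1}w_iw_{i+1}B&\mapsto0,\\
(-,-):& w_iw_{i+1}v_iv_{i+1}B&\mapsto0.
\end{array}
\]
In each line the other terms arising from part 3 of Lemma \ref{product} vanish.
Indeed, $F_iB$ has the same core as $T$, and each such term has a consecutive
subproduct whose core is $-2$ at $i$ or $2$ at $i+1$. By (\ref{TB}) we obtain
the last five rows of the table.

{\em Pure words.} Suppose that $W$ is pure, so $B=X^k$. Then $F_iB$ is an
iterated extension of the complexes
\[
X^jTX^{k-1-j}\cong\langle X^{k-1}\rangle[k-1-2j],\qquad 0\le j<k .
\]
Substituting $\langle X^{k-1}\rangle$ for $B$ gives another pure word. By
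induction its polynomial at $\mu'$ has exponents of one parity only. The
connecting maps in the long exact sequences therefore vanish on the
multiplicity spaces of $L(\mu')$, and we get the factor $[k]$. This proves the
proposition for pure words. The remaining case is settled in the next
subsection.

\subsection{A splitting lemma}

We first note that {\em a pure word is a direct sum of shifts of irreps.}
Suppose that $\cP(W;\mu)\ne0$, and match each arc with the token that it does
not release. The exponents in $\prod[k_C]$ have the parity of $\sum(k_C-1)$,
which is the number of times that a token is released. Consider a token at $d$,
matched with an arc whose left end is $l$. It is released by the smaller arcs
above $d$. Modulo two, their number is the number of free vertices between $l$
and $d$, which is $\pi(d)-\pi(l)-\hf$. Summing over the tokens shows that Lemma
\ref{parity} applies.

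\begin{lemma}\label{split}
Let $B$ be a word of $k\ge1$ tokens at $i+\hf$, and let $T=w_iv_{i+1}$.
\begin{enumerate}
\item If $B=X^k$, then $F_iB\cong\bigoplus_{j=0}^{k-1}TX^{k-1}[-2j]$.
\item If $B'$ is obtained by deleting a $Y$ from $B$, then
$F_iB\cong TB'\oplus TB'[1-2k]$.
\end{enumerate}
\end{lemma}
\begin{pf}
After twisting by a power of $\Ber$ we may take $i=0$. We work with
$\g=gl(k|k)$ and $\lv=gl(1|1)^{k}$. Then $X$ is the trivial module of $gl(1|1)$,
and $T$ is its natural module. Let $\cH_k$ be a graded space with Poincar\'e
polynomial $t^{\binom k2}[k]!$. The result for pure words and (\ref{TB}) give
\begin{equation}\label{flag}
X^k\cong\cH_k\otimes\one,\qquad TX^{k-1}\cong\cH_{k-1}\otimes V .
\end{equation}
As $F_0\one=V$, part 1 follows. It also follows that $B$ is an iterated
extension of shifts of $\one$, so that $F_0B=B\otimes V$. In the same way $TB'$
is an iterated extension of shifts of $V$.

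{\em Step 1.} Put $R=\Ext^*_\g(\one,\one)$ and
$S=\Ext^*_\lv(\one,\one)=\C[x_1,\dots,x_k]$. We show that, after rescaling the
$x_j$,
\begin{equation}\label{ring}
R=\C[\sigma_1,\dots,\sigma_k]\subset S,\qquad \Ext^*_\g(V,V)=R/(\sigma_k),
\end{equation}
where the $\sigma_j$ are the elementary symmetric polynomials. For $q=1$ the
first equality is a case of the restriction theorem of \cite{BKN}.

By adjunction, (\ref{top}) and (\ref{flag}), we have
$S\cong\Hom^*(\one,X^k)\cong\cH_k\otimes R$ as $R$ modules. So $R$ embeds in
$S$, is a direct summand of it, and has Hilbert series
$\prod_{j\le k}(1-t^{2j})^{-1}$. Likewise
$\cH_{k-1}\otimes\Ext^*(V,V)\cong\C[x_2,\dots,x_k]$, so $\Ext^*(V,V)$ has Hilbert
series $\prod_{j<k}(1-t^{2j})^{-1}$.

Consider the map $R\to\Ext^*(V,V)$, $u\mapsto u\otimes1_V$. Over $\lv$, the
module $V$ is the sum of the natural modules of the blocks, and the $j$th of
these has $\Ext$ algebra $S/(x_j)$. Hence each element of the kernel is
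divisible in $S$ by $\sigma_k=x_1\cdots x_k$. By the Hilbert series, the kernel
is nonzero in degree $2k$. So it contains $\sigma_k$, and it equals
$R\cap\sigma_kS=\sigma_kR$. The Hilbert series now give the second equality in
(\ref{ring}).

For $k=2$ we conclude that $R=\C[\alpha x_1+\beta x_2,\,x_1x_2]$. Here
$\alpha\beta\ne0$, because $S$ is finite over $R$. For general $k$, restriction
to $\lv$ factors through the Levi subalgebra in which two adjacent blocks are
merged. After we rescale the $x_j$ by the powers of $\beta/\alpha$, the ring $R$
is therefore fixed by all adjacent transpositions. Its Hilbert series gives the
first equality.

{\em Step 2.} Let $p<k$ be the number of letters $X$ in $B$. Let $C_j$ be the
cone of $\sigma_j:\one[-2j]\to\one$, and put
\[
\Omega'=C_{p+1}\otimes\dots\otimes C_{k-1},\qquad \Omega=\Omega'\otimes C_k .
\]
The $\sigma_j$ form a regular sequence. By (\ref{ring}), both
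$\Hom^*(\one,\Omega)$ and $\Hom^*(V,\Omega'\otimes V)$ are therefore isomorphic
to $\bar R=R/(\sigma_{p+1},\dots,\sigma_k)$. They are generated by the canonical
maps $\one\to\Omega$ and $V\to\Omega'\otimes V$.

Write $B=R\Ind N$, where $N$ is the outer tensor product of the letters. The
class $x$ acts as zero on $Y$, since $\Hom^*(\one,Y)=\C$ implies
$\Hom(Y[-2],Y)=0$. For $j>p$, every monomial of $\sigma_j$ contains a variable
belonging to a letter $Y$. Thus $\sigma_j\otimes1_N=0$, over $\lv$ and, by
(\ref{top}), over $\p$. Consequently each morphism $M\to N$ over $\p$ extends to
$C_j\otimes M$. By adjunction, each element of $\Hom^*(\one,B)$ extends to
$\Omega$.

By (\ref{top}), $\Hom^*(\one,B)$ is the polynomial ring in the $p$ variables
belonging to the letters $X$. This is a free $\bar R$ module on the graded space
$\cH_p$. Extending a basis gives a map $\cH_p\otimes\Omega\to B$ which is
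bijective on $\Hom^*(\one,-)$. Its cone is bounded and has only trivial
composition factors. A nonzero lowest cohomology group of the cone would
receive a nonzero map from $\one$, so the cone is zero.

The class $x$ also acts as zero on the projective module $T$. The same argument,
with $V$ in place of $\one$, applies to $TB'$. Thus
\[
B\cong\cH_p\otimes\Omega,\qquad TB'\cong\cH_p\otimes\Omega'\otimes V .
\]
Finally $\sigma_k\otimes1_V=0$, so $C_k\otimes V\cong V\oplus V[1-2k]$. This
proves part 2.
\end{pf}

\noindent{\em End of the proof of Proposition \ref{reduced}}: Let $C$ have
unmarked ends. If $k=0$, then $F_iW=0$. Otherwise Lemma \ref{split} and
(\ref{TB}) give the factors $t^{1-k}(1+t^2+\dots+t^{2k-2})=[k]$ and
$t^{1-k}(1+t^{2k-1})$. These are the first two rows of the table.\hfill$\Box$

\subsection{Line bundles}

Let $W$ be any word in the letters $v,w,X$. Call it {\em alternating} if, for
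each $a$, the letters $v_a$ and $w_a$ occur in $W$ alternately. To an
alternating word we attach tokens and marks as follows.
\begin{itemize}
\item Each letter $X_d$ is a token. Let $p_d$ be their number.
\item If there are $c>0$ letters at the vertex $a$, put
$b_a=\lfloor(c-1)/2\rfloor$. Place $b_a$ tokens $Y$ at $a-\hf$ if the first of
these letters is $v_a$, and at $a+\hf$ if it is $w_a$.
\item If $c>0$ is even, mark $a$ with $+$ in the first case and with $-$ in the
second.
\end{itemize}
These data define the factors $f_C$ by the table. For each pair of letters with
$y$ before $z$ in $W$, count $m(y)m(z)$ if $y$ has the smaller position,
$n(y)n(z)$ if $z$ has the smaller position, and zero if the positions agree.
Let $\ell(W)$ be the total, and put
\[
D(W)=\ell(W)+\sum_a\binom{b_a}2+\sum_d\binom{p_d}2 .
\]

\begin{theorem}\label{words}
If $W$ is not alternating, then $W=0$. If it is alternating, then all its
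composition factors have the core of $W$, and for $\mu$ with this core
\[
\cP(W;\mu)=t^{D(W)}\prod_{C\ \mathrm{an\ arc\ of}\ \mu}f_C .
\]
\end{theorem}
\begin{pf}
The statements on vanishing and on the core follow from part 2 of Lemma
\ref{product}.

We need one more exchange relation, namely $X_dX_{d'}\cong X_{d'}X_d$ for
$d<d'$. Every diagram of size $2|2$ with zero core has an arc $(i,i+1)$. The
functor $F_i$ kills both words unless $i+\hf$ is $d$ or $d'$. In that case it
replaces one token by $T$, which commutes with the other token by Lemma
\ref{exchange}. So the two words have the same multiplicities. The first is
pure, and by Lemma \ref{parity} they are isomorphic.

Together with Lemma \ref{exchange}, this shows that $W[\ell(W)]$ is unchanged
when we exchange adjacent letters of different positions. Sort $W$ by position,
keeping the order of the letters at each position. If $m_a$ is the number of
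letters $v_a$, the sorted word has
\[
\ell=\binom m2-\sum_a\binom{m_a}2-\sum_d\binom{p_d}2 .
\]
At a vertex $a$, with $b=b_a$, Lemma \ref{exchange} gives
\begin{align*}
v_a(w_av_a)^b&\cong Y_{a-\hf}^bv_a[b],&
(v_aw_a)^{b+1}&\cong Y_{a-\hf}^bv_aw_a[b],\\
w_a(v_aw_a)^b&\cong w_aY_{a+\hf}^b,&
(w_av_a)^{b+1}&\cong w_av_aY_{a+\hf}^b[b].
\end{align*}
In all four cases $\binom{m_a}2$ minus the shift equals $\binom b2$. The word is
now reduced, and Proposition \ref{reduced} applies.
\end{pf}

A line bundle on a flag supervariety has cohomology
$\Ber^{c_1}\cdots\Ber^{c_r}$, for some integers $c_j$. To the module $\Ber^c$ of
$gl(m|n)$ attach the word
\[
X_{c+\hf}^{\,n}\,v_cv_{c-1}\cdots v_{c-m+n+1}\quad(m\ge n),\qquad
X_{c+\hf}^{\,m}\,w_{c+1}w_{c+2}\cdots w_{c+n-m}\quad(m<n).
\]
This word has a single composition factor, as all its arcs must cover $c+\hf$.
By Theorem \ref{words} and Lemma \ref{parity}, it is $\cH_k\otimes\Ber^c$ with
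$k=\min(m,n)$. This proves the following.

\begin{corollary}\label{line}
Let $W$ be the concatenation of the words attached to the blocks, and let
$k_j=\min(m_j,n_j)$. Then
\[
\cP(\Ber^{c_1}\cdots\Ber^{c_r};\mu)=
\frac{\cP(W;\mu)}{\prod_j t^{\binom{k_j}2}[k_j]!}.
\]
\end{corollary}

On a complete flag supervariety, $W$ is just the sequence of labels of the line
bundle, and there are no tokens $X$. Then $\cP(W;\mu)$ is either zero, or a power
of $t$ times
\[
\prod_{C\ \mathrm{with\ unmarked\ ends}}(1+t^{2k_C-1}).
\]
So the total multiplicity of an irrep in the cohomology is zero or a power of
two. Here are three examples.
\begin{enumerate}
\item For a dominant weight and the standard $s$, there are no tokens and all
marks are $+$. The multiplicity is one if each arc has exactly one marked end,
and zero otherwise. This is the known rule for Kac modules \cite{Br}.
\item The structure sheaf for $s=(+,-,+,\dots,-,+)$ and $gl(k+1|k)$ gives
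$v_0(w_0v_0)^k$. Only $\one$ occurs, with polynomial
$\prod_{j=1}^k(1+t^{2j-1})$.
\item The structure sheaf for $s=(+,-,-,+)$ gives $v_0w_0w_1v_1$. We find
$H^0=\one$, while $H^1$ has the factors $\one$, $\Ber$, $\Ber^{-1}$ and the
irrep of dimension $14$. As a check for $q=1$, the associated graded sheaf is
$\Lambda(\mathcal O(-1,0)^{\oplus4})$ on $\mathbb P^1\times\mathbb P^1$, whose
$H^1$ has dimension $6+8+3=17$.
\end{enumerate}

\subsection{Irreducible bundles}

For a diagram $\lambda$, let $W_\lambda$ be the pure word with the core of
$\lambda$ and with a token $X_{a+\hf}$ for each cross $a$ of $\lambda$. For $\nu$
of the same size and core, put
\[
A_{\lambda\nu}=\prod_{C\ \mathrm{an\ arc\ of}\ \nu}[k_C],
\]
the product being computed for $W_\lambda$. Write $\nu\le\lambda$ if, for every
$j$, the $j$th cross of $\nu$ lies weakly to the left of the $j$th cross of
$\lambda$. If $A_{\lambda\nu}\ne0$, each arc of $\nu$ is matched with a token
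under it, so $\nu\le\lambda$. Also $A_{\lambda\lambda}=1$, since each arc of
$\lambda$ receives exactly one token. Intervals in this order are finite. Hence
$A^{-1}=\sum_{j\ge0}(1-A)^j$ exists and has entries in $\Z[t,t^{-1}]$.

\begin{theorem}\label{general}
For all diagrams $\lambda^j$ of sizes $m_j|n_j$, and all $\mu$,
\[
\cP\big(L(\lambda^1)\cdots L(\lambda^r);\mu\big)=t^{-\sum_j\binom{m_j}2}
\sum_{\nu^1,\dots,\nu^r}\ \prod_{j}(A^{-1})_{\lambda^j\nu^j}\
\cP(W_{\nu^1}\cdots W_{\nu^r};\mu).
\]
The sum is finite, and its terms are given by Theorem \ref{words}. If no vertex
belongs to the cores of two of the $\lambda^j$, then all the cohomology groups
are semisimple.
\end{theorem}
\begin{pf}
Pure words split, so reading $t$ as $[-1]$ we have
\begin{equation}\label{decomp}
W_\lambda\cong\bigoplus_{\nu\le\lambda}t^{\binom m2}A_{\lambda\nu}\,L(\nu).
\end{equation}
Multiply $r$ such decompositions. This expresses the polynomials of the words
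$W_{\nu^1}\cdots W_{\nu^r}$ through those of the products of irreps, by means of
the matrix $A\otimes\dots\otimes A$. Each product of irreps is a summand of a
shift of the corresponding word. For fixed $\mu$, the word contributes only if
all its tokens lie under arcs of $\mu$. So both families of polynomials have
finite support, and we may invert the matrix.

If the cores are disjoint, $W_{\lambda^1}\cdots W_{\lambda^r}$ is a shift of a
pure word after sorting. Its cohomology is then semisimple, and so is that of
its summand.
\end{pf}

The setting of \cite{Z96} is $r=2$, with second block $0|1$. Suppose that the
highest weight $\lambda$ of the fibre is that of a finite dimensional irrep of
$\g$. By adjunction, this irrep is the socle of $H^0$; it is the space of vector
coherent states. Theorem \ref{general} gives the remaining composition factors
of $H^0$, as well as those of the higher groups. When the cores of the blocks
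are disjoint, it shows that the coherent states exhaust the sections.

We end with the analogue of Bott's regularity condition.

\begin{theorem}\label{vanishing}
The bundle with factors $L(\lambda^1),\dots,L(\lambda^r)$ has nonzero cohomology
if and only if, at every vertex, the symbols $>$ and $<$ occur alternately in
the sequence $\lambda^1,\dots,\lambda^r$.
\end{theorem}
\begin{pf}
Necessity follows from part 2 of Lemma \ref{product}. We prove sufficiency in
three steps.

{\em An alternating word is nonzero.} Put a cross at each marked vertex. Then,
for each token in turn, put a cross at the nearest free vertex on its left
which has no cross yet. In the resulting diagram no right end of an arc is
marked. The arcs with unmarked ends correspond to the tokens, and each covers
its own token, because no $\circ$ separates that token from its cross. So each
of these arcs receives at least one token, and all $f_C$ are nonzero.

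{\em If $b$ is a free vertex of $\lambda$, then $v_bL(\lambda)\ne0$.} Suppose
first that $b$ carries $\circ$, and let $\mu$ be obtained by replacing this
symbol by $>$. By Theorem \ref{words}, $L(\mu)$ occurs in $v_bW_\lambda$, and it
occurs in $v_bW_\nu$ only if $\nu\ge\lambda$. By (\ref{decomp}) it must occur in
$v_bL(\lambda)$. If $b$ carries $\times$, it is not the right end of an arc. We
then use the mirror image of this argument. Diagrams are specified by the right
ends of their arcs, tokens are placed just to the left of these ends, and $\mu$
has $>$ at $b$ and the same right ends as $\lambda$.

{\em The general case.} Let $I$ be an interval containing all symbols other
than $\circ$ of all the $\lambda^j$. Let $Z_j$ be a product of the $v_b$ for
which $b\in I$ is free in $\lambda^j$. Each $v_bL(\nu)$ with $b$ free is a
summand of a shift of a pure word, so the second step can be iterated. It gives
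$Z_jL(\lambda^j)\ne0$. No free vertex separates the tokens of $Z_jW_{\lambda^j}$,
so this word is a sum of shifts of a single irrep. The nonzero complex
$Z_jL(\lambda^j)$ is a sum of shifts of the same irrep.

Choose words $Z_j'$ in $v$ and $w$ so that the core symbols alternate at every
vertex in
\[
M=Z_1L(\lambda^1)Z_1'\,Z_2L(\lambda^2)Z_2'\cdots Z_rL(\lambda^r)Z_r' .
\]
We also arrange that the sequence of symbols at each vertex ends with the
sequence coming from $\lambda^1,\dots,\lambda^r$ alone. Then $M\ne0$ by the first
step.

At $t=1$, the formula of Theorem \ref{words} depends only on the positions of
the letters $X$ and on the sequence of letters at each vertex. By Theorem
\ref{general}, $M$ therefore has the same total multiplicities as
$Z\,L(\lambda^1)\cdots L(\lambda^r)$, for a suitable word $Z$ in $v$ and $w$.
Hence $L(\lambda^1)\cdots L(\lambda^r)\ne0$.
\end{pf}

\section{\normalsize CONCLUSION}

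We have determined the composition factors, and hence the character, of each
cohomology group of each irreducible homogeneous bundle for classical and
quantum $GL(m|n)$. When the cores of the blocks are disjoint, this determines
the groups as modules. When they overlap, nonsplit extensions can occur, and we
have not described them. The formula for line bundles involves no cancellation,
whereas that of Theorem \ref{general} contains signs; a positive rule for
fibres of higher dimension would be of interest. Nonintegral weights and roots
of unity are not covered by our arguments.

\end{document}
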